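\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sph}{\mathbb S^1}
\newcommand{\Har}{\mathcal H}
\newcommand{\Min}{\mathcal M}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ext}{ext}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Martin boundary of killed random walks on ergodic planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nearest-neighbour random walks in stationary ergodic planar media in which the Green function decays exponentially. Examples are random potentials on $\ZZ^2$ and Penrose tilings with arbitrary local weights. Without independence, weak disorder or exact solvability, we classify the positive harmonic functions. Almost surely, every minimal one is an exponential up to a subexponential factor, and the exponents that occur are exactly the extreme points of a deterministic convex body. A given exponent occurs once, and no exponent occurs more than twice. We deduce that the Martin kernel converges in probability in all but countably many directions. This extends the Ney and Spitzer theorem to planar disordered media.
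\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

\subsection{The Ney and Spitzer theorem}
Take an irreducible random walk on $\ZZ^d$ with bounded steps, translation-invariant kernel $p$ and Green function $G$. If it has a drift, or if it is killed at a positive rate, then
\[
 W=\Bigl\{\zeta\in\RR^d:\sum_y p(0,y)e^{\zeta\cdot y}\leq1\Bigr\}
\]
is a smooth and strictly convex body. Ney and Spitzer \cite{NS} (see \cite[Sec.~25]{Wo} for the killed case) proved that
\begin{equation}\label{eq:NS}
 \lim_{y\to\infty,\ y/|y|\to v}\frac{G(x,y)}{G(0,y)}=e^{\zeta\cdot x},
\end{equation}
where $\zeta$ is the point of $\partial W$ with outer normal $v$. These exponentials are the minimal harmonic functions. The single convex body $W$ therefore describes the decay of $G$, the limits of the Martin kernel and the cone of positive harmonic functions.

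\subsection{Inhomogeneous media}
Some versions of \eqref{eq:NS} are known without translation invariance, for instance for finite perturbations and quadrants \cite{KM} and for periodic walks \cite{Du}. Boutillier and Raschel \cite{BR} obtained one for isoradial graphs, which may be inhomogeneous at every scale. They use the elliptic weights of \cite{BdTR}, for which the Green function is a contour integral of explicit exponential functions. They point out that the Martin boundary appears to be out of reach for general perturbations at infinitely many sites.

The basic model of such a perturbation is a stationary random medium. There the Green function has a deterministic rate of decay $\alpha(y)$, the Lyapunov exponent \cite{Sz,Ze1,Ze2}, and $W$ can be defined as the convex body with support function $\alpha$. Much less is known about harmonic functions. Groathouse, Janjigian and Rassoul-Agha \cite{GJR} construct some with stationary logarithmic increments, on an enlarged probability space. Cardaliaguet and Souganidis \cite{CS} construct the analogous correctors for viscous Hamilton--Jacobi equations, at extreme points. These are existence results. They do not say whether the functions are unique, whether there are others, or whether the Martin kernel converges.

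\subsection{The case of planar media}
Planarity has been very effective for related models. For simple random walk on transient triangulations of bounded degree, the Martin boundary is a circle \cite{ABGN,HP}; see also \cite{Na} for plane domains. For directed polymers, limits like \eqref{eq:NS} are proved in \cite{JR} under regularity assumptions on the free energy, and in \cite{BL} for a shear-invariant model.

The closest precedent is at zero temperature. Building on Damron and Hanson \cite{DH}, Ahlberg and Hoffman \cite{AH} showed that in planar first-passage percolation every geodesic ray has an asymptotically linear Busemann function. The linear forms that occur make up a deterministic set, and each given one almost surely occurs for a single ray from the origin.

A full classification needs two more things. One must identify the exponents that occur, and one must count the harmonic functions attached to \emph{exceptional} exponents, which depend on the medium. Such exponents do exist in the inverse-gamma polymer \cite{BFS}. As far as we know, the count has been done only in exactly solvable models, such as exponential last-passage percolation \cite{Co} and the directed landscape, whose Martin boundary is described in \cite{RS}.

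\subsection{Main results}
We settle both questions for uniformly elliptic walks in an arbitrary stationary ergodic planar medium, assuming that $W$ has an interior point. Say that a positive function $h$ has \emph{tilt} $\zeta\in\RR^2$ if
\[
 \log h(x)=\zeta\cdot x+o(|x|)\qquad(x\to\infty).
\]
The precise statements are in Section~\ref{sec:statements}. Their content is as follows.
\begin{itemize}
\item Almost surely, all minimal harmonic functions have a tilt, and the tilts that occur are exactly the extreme points of $W$. A given extreme point $\zeta$ almost surely carries one such function $h_\zeta$. Simultaneously for all $\zeta$, there are at most two (Theorem~\ref{thm:structure}).
\item In every direction $v$ where $\alpha$ is differentiable, hence in all but countably many directions,
\[
 \lim_{y\to\infty,\ y/|y|\to v}\frac{G(x,y)}{G(0,y)}=h_{\nabla\alpha(v)}(x)
\]
in probability. The convergence is almost sure unless $v$ lies in a flat piece of $\alpha$ that ends at a corner (Theorem~\ref{thm:kernel}).
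\item Both results come from an exact identity. The logarithmic gradients at $x$ of all positive harmonic functions fill a random convex body $C(x)$, and \emph{the mean area of $C(x)$ equals the area of $W$} (Theorem~\ref{thm:area}). The functions $h_\zeta$ already account for this area, which leaves no room for further minimal functions.
\end{itemize}

The area identity and its use for classification are the main new ingredients. The other tools are borrowed. The order structure comes from Fomin's identity \cite{Fo} and from van der Holst's argument \cite{vdH} on zeros of harmonic functions. The construction of stationary functions by averaging follows \cite{DH,GJR}. Positivity of Jacobians of harmonic maps is a classical tool of two-dimensional homogenization \cite{AN}, and comparing a bulk count with a boundary term goes back to Burton and Keane \cite{BK}. We do not prove that $\alpha$ is differentiable, which is false in this generality (Section~\ref{sec:layers}). Nor do we decide for which media exceptional exponents exist.

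Section~\ref{sec:prelim} introduces the model and the consequences of planarity. Section~\ref{sec:main} states the three theorems and derives the first two from the third. Section~\ref{sec:iso} returns to isoradial graphs. Section~\ref{sec:area} proves the area identity.

\section{Planar graphs, Green functions and harmonic functions}\label{sec:prelim}

\subsection{Ergodic planar graphs}
Fix $\kappa\in(0,1)$. A \emph{medium} $\omega$ consists of the following data.
\begin{itemize}
\item A plane graph with straight edges, whose faces are convex polygons tiling $\RR^2$ edge to edge. Edge lengths lie in $[\kappa,1/\kappa]$ and face angles in $[\kappa,\pi-\kappa]$.
\item Transition probabilities with $p(x,y)\geq\kappa$ if $x\sim y$, $p(x,y)=0$ otherwise, and $\sum_yp(x,y)\leq1$. The missing mass is the probability of being killed.
\end{itemize}
Such a graph is $3$-connected, has bounded degrees and faces of bounded size, and its graph distance is comparable to the Euclidean distance. Let $T_z\omega$ be $\omega$ translated by $-z$. We assume that $\omega$ is random, with a law $\PP$ that is invariant and ergodic under $(T_z)_{z\in\ZZ^2}$. Laws that are ergodic under $\RR^2$ are included, since they are ergodic under a suitable square lattice \cite{PS}.

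We extend every function $f$ on the vertices to the plane. Its value at the barycentre of a face is the mean of its values at the vertices of that face. It is affine on each triangle formed by an edge and an adjacent barycentre. This extension is linear in $f$ and commutes with translations. Points interior to one of these triangles are called \emph{generic}.

A function is \emph{harmonic} if $f(x)=\sum_yp(x,y)f(y)$ at every vertex. If $f$ is positive and superharmonic, then $f(x)\geq\kappa f(y)$ for $x\sim y$. Hence there is a constant $L=L(\kappa)$ such that
\begin{equation}\label{eq:harnack}
 |\nabla\log f|\leq L .
\end{equation}
The set $\Har$ of positive harmonic functions with $h(0)=1$ is thus compact and convex. Its extreme points are the \emph{minimal} functions. They form the minimal Martin boundary $\Min$, and every $h\in\Har$ is the barycentre of a probability measure on $\Min$, see \cite[Sec.~24]{Wo}.

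\subsection{Exponential decay of the Green function}
Let $F(x,y)$ be the probability that the walk started at $x$ visits $y$. A point $y\in\RR^2$ in the second argument stands for a nearest vertex, chosen in a translation-covariant way. The following form of the shape theorem is standard, see \cite{Ze1,Ze2}.

\begin{lem}\label{lem:shape}
There is a deterministic, convex, positively homogeneous function $\alpha\geq0$ on $\RR^2$ such that, almost surely,
\[
 \sup_{|x|,|y|\leq n}\bigl|\log F(x,y)+\alpha(y-x)\bigr|=o(n).
\]
\end{lem}

\begin{proof}
On vertices, $a=-\log F$ satisfies the triangle inequality and $0\leq a(x,y)\leq C|x-y|$. Kingman's theorem gives the limit $\alpha(z)$ of $a(0,nz)/n$ for $z\in\ZZ^2$. By the Lipschitz bound, this limit is invariant under all translations, hence deterministic, and $a(0,y)=\alpha(y)+o(|y|)$.

Given $\eps>0$, choose $R$ so that the event $\{|a(0,y)-\alpha(y)|\leq\eps|y|\text{ for all }|y|\geq R\}$ has positive probability. By the ergodic theorem, every $x$ with $|x|\leq n$ is within $o(n)$ of some $z$ for which $T_z\omega$ lies in this event. The Lipschitz bound concludes the proof.
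\end{proof}

Set
\[
 W=\{\zeta\in\RR^2:\zeta\cdot y\leq\alpha(y)\text{ for all }y\}.
\]
Throughout the paper we assume that
\begin{equation}\label{eq:H}
 W\text{ has non-empty interior.}\tag{H}
\end{equation}
Equivalently, $\alpha(y)+\alpha(-y)>0$ for $y\neq0$. This holds if the killing probability is bounded below. It holds for simple random walk in a bounded, non-negative, non-zero i.i.d.\ potential \cite{Ze1}, and for homogeneous walks with drift. Under \eqref{eq:H} the walk is transient, and its Martin kernel is
\[
 M(x,y)=\frac{G(x,y)}{G(0,y)}=\frac{F(x,y)}{F(0,y)}.
\]
Since $h(x)\geq F(x,y)h(y)$ at vertices for $h\in\Har$, Lemma~\ref{lem:shape} gives
\begin{equation}\label{eq:growth}
 \log h(y)-\log h(x)\leq\alpha(y-x)+o(n),
\end{equation}
uniformly in $h\in\Har$ and $|x|,|y|\leq n$. In particular, the tilt of any $h\in\Har$ belongs to $W$.

We recall some facts on planar convex bodies. The set $\ext W$ of extreme points is closed, and $\partial W\setminus\ext W$ is a countable union of open segments. The exposed points of $W$ are dense in $\ext W$. They are the vectors $\nabla\alpha(v)$, where $v\in\Sph$ is a point of differentiability of $\alpha$. For $\zeta\in\partial W$, the set
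\[
 N(\zeta)=\{v\in\Sph:\zeta\cdot v=\alpha(v)\}
\]
is a closed arc. The arcs of two distinct extreme points are disjoint, unless these points are the ends of a segment of $\partial W$.

\subsection{Hitting kernels and total positivity}
Fix $\zeta_0$ in the interior of $W$. Put $\alpha_0(y)=\alpha(y)-\zeta_0\cdot y$, which is comparable to $|y|$, and $B_R=\{\alpha_0<R\}$. Let $\Gamma_R$ be the outer boundary of the union of the faces that meet the convex set $B_R$. It is a simple cycle of the graph. Each of its vertices is joined to $\partial B_R$ by a segment of bounded length inside one of these faces. So, for large $R$, three vertices of $\Gamma_R$ whose directions are bounded apart have the same cyclic order on $\Gamma_R$ as their directions on $\Sph$.

Let $H_R(x,z)$ be the probability that the walk from $x$ first hits $\Gamma_R$ at $z$. If $f$ is harmonic inside $\Gamma_R$, then
\begin{equation}\label{eq:poisson}
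 f=\sum_{z\in\Gamma_R}H_R(\cdot,z)f(z)\qquad\text{inside }\Gamma_R.
\end{equation}
On a fixed disc and for large $R$, each $H_R(\cdot,z)$ either vanishes or satisfies \eqref{eq:harnack}.

Let $x_1,x_2,x_3$ be distinct vertices in counterclockwise order on a face that lies strictly inside $\Gamma_R$. Let $z_1,z_2,z_3$ be in counterclockwise order on $\Gamma_R$. Then
\begin{equation}\label{eq:fomin}
 \det\bigl(H_R(x_i,z_j)\bigr)_{1\leq i,j\leq3}\geq0 .
\end{equation}
Indeed, Fomin's identity \cite{Fo} writes this determinant as $\sum_\sigma\operatorname{sgn}(\sigma)w_\sigma$. Here $w_\sigma\geq0$ is the weight of the triples of walks from $x_i$ to $z_{\sigma(i)}$ in which each walk avoids the loop-erasures of the previous ones. The three loop-erasures are disjoint paths across an annulus. So $w_\sigma=0$ unless $\sigma$ is a rotation, and rotations of three letters are even.

Write $a\wedge b=a_1b_2-a_2b_1$, and let $[\xi_1,\xi_2,\xi_3]=\frac12(\xi_2-\xi_1)\wedge(\xi_3-\xi_1)$ be the signed area of a triangle. For positive functions and generic $x$, set
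\[
 [f_1,f_2,f_3](x)=[\nabla\log f_1(x),\nabla\log f_2(x),\nabla\log f_3(x)]
 =\frac{\det(f_j,\partial_1f_j,\partial_2f_j)_j}{2f_1f_2f_3}(x).
\]
By the definition of the extension, this is a combination with positive coefficients of determinants $\det(f_j(x_i))$, taken over counterclockwise triples of vertices of the face containing $x$.

\subsection{The convex body of logarithmic gradients}
For generic $x$, define
\[
 C(x)=\{\nabla\log h(x):h\in\Har\}.
\]
If harmonic functions are normalized by $h(x)=1$, the map $h\mapsto\nabla\log h(x)$ is affine. Hence $C(x)$ is compact and convex, and each of its extreme points is the image of a minimal function.

\begin{prop}\label{prop:convex}
The set $\Min$ is compact. It carries a cyclic order such that $[h_1,h_2,h_3](x)>0$ for all generic $x$ and all distinct $h_1,h_2,h_3\in\Min$ in counterclockwise order.

If $\Min$ has at least three elements, then $h\mapsto\nabla\log h(x)$ is a homeomorphism from $\Min$ onto $\ext C(x)$. If the gradient of some $h\in\Har$ is an extreme point of $C(x)$, then $h$ is minimal. If it lies on a segment of $\partial C(x)$ joining two extreme points, then $h$ is a convex combination of the two corresponding minimal functions.
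\end{prop}

\begin{proof}
We first show that $\det(h_j(x_i))\neq0$ for distinct $h_1,h_2,h_3\in\Min$ and distinct vertices $x_1,x_2,x_3$ of a face. Otherwise a non-trivial combination $f$ of the $h_j$ vanishes at the $x_i$. After relabelling and scaling, $f=h_1-c_2h_2-c_3h_3$ with $c_2,c_3\geq0$. Minimality of $h_1$ shows that $f\not\equiv0$. As $f$ has a zero, it takes both signs. By the maximum principle, all components of $\{f>0\}$ and of $\{f<0\}$ are infinite.

The set $\{f>0\}$ is connected. Indeed, if $A$ is one of its components, then $f\mathbf 1_A$ is subharmonic and bounded by $h_1$. So $p^n(f\mathbf 1_A)$ increases to $c_Ah_1$ for some $c_A>0$. For two distinct components $A,A'$, we have $f\mathbf 1_A+f\mathbf 1_{A'}\leq\max(c_A,c_{A'})h_1$. Applying $p^n$ gives $c_A+c_{A'}\leq\max(c_A,c_{A'})$, which is absurd.

We now argue as in \cite{vdH}. By Menger's theorem there are three disjoint paths from the $x_i$ to $\{f\neq0\}$. Stop each of them just before it enters this set. Its last vertex is a zero of $f$ with a non-zero neighbour, so it has neighbours of both signs. The three stopped paths are then adjacent to each of three further disjoint connected sets:
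\begin{itemize}
\item a new vertex placed inside the face;
\item a finite connected subset of $\{f>0\}$;
\item a large circle, together with paths in $\{f<0\}$ leading to it.
\end{itemize}
This gives a $K_{3,3}$ minor in a planar graph, a contradiction.

Next, let $h\in\Min$. Formula \eqref{eq:poisson} writes $h$ as an average of the kernels $H_R(\cdot,z)/H_R(0,z)$. As $R\to\infty$, every limit of the averaging measures is a probability measure on $\Har$ with barycentre $h$, hence the Dirac mass at $h$. So $h$ is the limit of such kernels, at some points $z_R\in\Gamma_R$.

Given finitely many minimal functions, pass to a subsequence along which their points $z_R$ have a fixed cyclic order. By \eqref{eq:fomin} and the first part of the proof, every triple in this order satisfies $[h_1,h_2,h_3](x)>0$ for all generic $x$. Their gradients are therefore the vertices of a strictly convex polygon, in a cyclic order that does not depend on $x$.

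Suppose that $\Min$ has at least three elements; otherwise it is trivially compact. Then the gradient map is injective on $\Min$. By Carath\'eodory's theorem it sends $\Min$ onto $\ext C(x)$. The preimage of a face of $C(x)$ is a closed face of $\Har$, so the Krein--Milman theorem gives the last two assertions. Finally, $\ext C(x)$ is closed because we are in the plane. Its preimage $\Min$ is thus compact, and the continuous bijection $\Min\to\ext C(x)$ is a homeomorphism.
\end{proof}

\subsection{Going to infinity}
Let $R_n\to\infty$, and let $f_n$ be positive functions, harmonic inside $\Gamma_{R_n}$, with $f_n(0)=1$. We say that $(f_n)$ is \emph{carried} by a closed arc $I\subset\Sph$ if, for every neighbourhood $U$ of $I$,
\[
 \sum_{z\in\Gamma_{R_n},\ z/|z|\notin U}H_{R_n}(0,z)f_n(z)\longrightarrow0 .
\]

\begin{lem}\label{lem:carried}
The following statements hold almost surely.
\begin{enumerate}[label=\textup{(\alph*)}]
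\item Suppose that three sequences, with the same radii $R_n$, are carried by disjoint arcs in counterclockwise order and converge pointwise to $f^1,f^2,f^3$. Then $[f^1,f^2,f^3]\geq0$.
\item If $h\in\Har$ has tilt $\zeta\in\partial W$, the constant sequence $h$ is carried by $N(\zeta)$.
\item If $y_n\to\infty$, $y_n/|y_n|\to v$ and $R_n\sim(1-\eps)\alpha_0(y_n)$, then $M(\cdot,y_n)$ is carried by an arc around $v$ of length $O(\eps)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), discard from \eqref{eq:poisson} the terms outside small disjoint neighbourhoods of the arcs. By \eqref{eq:harnack} this does not change the limits. Then use \eqref{eq:fomin} and multilinearity.

For (b) and (c), note that $H_R\leq F$ and that $\Gamma_R$ has $O(R)$ vertices. In case (b), Lemma~\ref{lem:shape} bounds the term of index $z$ by $\exp(\zeta\cdot z-\alpha(z)+o(R_n))$. In case (c) it bounds this term by
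\[
 \exp\bigl(\alpha(y_n)-\alpha(z)-\alpha(y_n-z)+o(R_n)\bigr)
 =\exp\bigl(\eps\alpha_0(y_n)-\alpha_0(y_n-z)+o(R_n)\bigr).
\]
This is exponentially small unless $\alpha_0(y_n-z)\leq2\eps\alpha_0(y_n)$.
\end{proof}

\section{Main results and proofs}\label{sec:main}

\subsection{Statements}\label{sec:statements}
Recall that \eqref{eq:H} is assumed. A direction $v\in\Sph$ is called \emph{regular} if $\alpha$ is differentiable at $v$ and $\nabla\alpha(v)$ is not an end of a segment of $\partial W$. If $\alpha$ is differentiable on $\Sph$, every direction is regular. The functions $h_\zeta$ in the first theorem are those of the second.

\begin{thm}[limits of the Martin kernel]\label{thm:kernel}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\alpha$ is differentiable at $v$, then $M(\cdot,y)\to h_{\nabla\alpha(v)}$ pointwise in probability, as $y\to\infty$ with $y/|y|\to v$.
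\item If $v$ is regular, this convergence holds almost surely, simultaneously along all such sequences $y$.
\item Almost surely, for all regular $v$ at once, every limit point of $M(\cdot,y)$ in direction $v$ is a convex combination of the one or two minimal functions with tilt $\nabla\alpha(v)$.
\end{enumerate}
\end{thm}

\begin{thm}[the minimal Martin boundary]\label{thm:structure}
Almost surely, the following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $h\in\Min$ has a tilt $\zeta(h)$, and
\[
 \sup_{h\in\Min}\ \sup_{|x|\leq n}|\log h(x)-\zeta(h)\cdot x|=o(n).
\]
\item The map $h\mapsto\zeta(h)$ is a continuous surjection from $\Min$ onto $\ext W$, and it weakly preserves the cyclic order. Every fibre has one or two elements, and at most countably many fibres have two.
\item Every function of $\Har$ that has a tilt is a convex combination of the minimal functions with that tilt. In particular, its tilt is an extreme point of $W$.
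\end{enumerate}
Moreover, for each fixed $\zeta\in\ext W$, almost surely $\Har$ contains exactly one function $h_\zeta$ with tilt $\zeta$.
\end{thm}

For example, if $W$ is a polygon with $k$ vertices, then there are exactly $k$ minimal harmonic functions. In the next statement, $|\cdot|$ denotes area.

\begin{thm}[the area identity]\label{thm:area}
We have $\displaystyle\EE\int_{[0,1]^2}|C(x)|\,\ud x=|W|$.
\end{thm}

\subsection{Stationary harmonic functions}\label{sec:stationary}
For a positive function $f$, write $S_zf=f(z+\cdot)/f(z)$. A \emph{stationary harmonic function} is a random pair $(\omega,h)$, possibly defined on an enlarged probability space, such that $\omega$ has law $\PP$, $h\in\Har(\omega)$, and the law of the pair is invariant under all $(T_z,S_z)$. Its \emph{mean} is the vector $\zeta$ with $\zeta\cdot z=\EE\log h(z)$ for $z\in\ZZ^2$.

Birkhoff's theorem in each rational direction, together with \eqref{eq:harnack}, shows that $h$ almost surely has a tilt. This tilt is a random point of $W$ with expectation $\zeta$. So \emph{if the mean $\zeta$ is an extreme point of $W$, the tilt is almost surely $\zeta$}.

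The functions with $f(0)=1$ that satisfy \eqref{eq:harnack} form a compact metric space. For pairs $(\omega,f)$ with first marginal $\PP$, we use stable convergence. This is convergence of the expectations of bounded functions that are measurable in $\omega$ and continuous in $f$. We need three standard facts about it \cite{Cr}.
\begin{itemize}
\item Every sequence has a convergent subsequence.
\item If $f$ belongs to a given random closed set with probability tending to one, then so does the limit, almost surely.
\item Convergence to a limit that is a function of $\omega$ is convergence in probability.
\end{itemize}

\begin{lem}\label{lem:average}
Let $n_m\to\infty$. Let $f_m$ be random positive functions that satisfy \eqref{eq:harnack}, are harmonic in $[-2n_m,2n_m]^2$, and are such that
\begin{equation}\label{eq:almostlinear}
 \frac1{n_m}\sup_{x\in[-n_m,n_m]^2}\Bigl|\log\frac{f_m(x)}{f_m(0)}-\zeta\cdot x\Bigr|\longrightarrow0\quad\text{in probability.}
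\end{equation}
Let $z_m$ be independent and uniform in $\ZZ^2\cap[-n_m,n_m]^2$. Then every limit point of $(T_{z_m}\omega,S_{z_m}f_m)$ is a stationary harmonic function with mean $\zeta$. It is minimal if the $f_m$ are.
\end{lem}

\begin{proof}
The law of $z_m$ is asymptotically translation invariant, so the limit is stationary. Harmonicity is a closed condition, and so is minimality by Proposition~\ref{prop:convex}. For a basis vector $e$, the average of $\log f_m(z+e)-\log f_m(z)$ over the square telescopes. By \eqref{eq:almostlinear} and bounded convergence, its expectation tends to $\zeta\cdot e$.
\end{proof}

We shall also use Stokes' formula for Lipschitz functions on a square $Q$,
\begin{equation}\label{eq:stokes}
 \int_Q\nabla U\wedge\nabla V=\oint_{\partial Q}U\,\ud V .
\end{equation}
It implies that Jacobians converge weakly when uniformly Lipschitz functions converge uniformly. Apply this to the functions $n^{-1}\log h_j(n\,\cdot)$. If $h_1,h_2,h_3\in\Har$ have tilts $\zeta_1,\zeta_2,\zeta_3$, we obtain
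\begin{equation}\label{eq:meanarea}
 \frac1{n^2}\int_{[0,n]^2}[h_1,h_2,h_3](x)\,\ud x\longrightarrow[\zeta_1,\zeta_2,\zeta_3].
\end{equation}

\begin{prop}\label{prop:stationary}
For each $\zeta\in\ext W$ there is a unique stationary harmonic function $h_\zeta$ that is minimal and has mean $\zeta$. It is a measurable function of $\omega$. The map $\zeta\mapsto h_\zeta$ is continuous in probability, and it almost surely preserves the cyclic order of any three given points.
\end{prop}

\begin{proof}
\emph{Existence.} Let $\zeta=\nabla\alpha(v)$ be exposed, and let $Y_m\to\infty$ be deterministic points with $Y_m/|Y_m|\to v$. By Lemma~\ref{lem:shape}, uniformly in $|x|\leq|Y_m|$,
\[
 \log M(x,Y_m)=\alpha(Y_m)-\alpha(Y_m-x)+o(|Y_m|).
\]
Subgradients of $\alpha$ near $v$ are close to $\zeta$. So, if $n_m/|Y_m|\to0$ slowly enough, then
\begin{equation}\label{eq:greenlinear}
 f_m=M(\cdot,Y_m)\text{ satisfies the assumptions of Lemma~\ref{lem:average}.}
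\end{equation}
Consequently, almost surely some function of $\Har$ has tilt $\zeta$.

The maximum of $h(mv)/h(-mv)$ over $\Har$ is attained at a minimal function $g_m$, which we choose measurably. By the previous paragraph,
\[
 \log g_m(mv)-\log g_m(-mv)\geq2m\alpha(v)-o(m).
\]
Combined with \eqref{eq:growth}, this gives, for $|x|\leq m$,
\[
 2m\alpha(v)-\alpha(mv-x)-o(m)\leq\log\frac{g_m(x)}{g_m(-mv)}\leq\alpha(mv+x)+o(m).
\]
When $|x|=o(m)$, both bounds equal $m\alpha(v)+\zeta\cdot x+o(|x|)+o(m)$. So $g_m$ satisfies \eqref{eq:almostlinear} if $n_m/m\to0$ slowly enough. Lemma~\ref{lem:average} now provides a stationary minimal function with mean $\zeta$. For a general extreme point, take a stable limit along exposed points.

\emph{Uniqueness.} Let $h_1,h_2$ be stationary minimal functions with mean $\zeta$. Let $h_3$ be one whose mean is another extreme point. Couple the three independently given $\omega$, so that they are jointly stationary. By Proposition~\ref{prop:convex}, the sign of $[h_1,h_2,h_3](x)$ does not depend on $x$. Hence \eqref{eq:meanarea} and stationarity give
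\[
 \EE\int_{[0,1]^2}\bigl|[h_1,h_2,h_3](x)\bigr|\,\ud x=0 .
\]
The function $h_3$ differs from $h_1$ and $h_2$, since its tilt does. The integrand is thus positive on the event $h_1\neq h_2$, and so $h_1=h_2$ almost surely. Taking two conditionally independent copies of the same function shows that it is a function of $\omega$.

If $\zeta_m\to\zeta$, every stable limit of $h_{\zeta_m}$ is stationary and minimal with mean $\zeta$, so it equals $h_\zeta$. Finally, three distinct extreme points are not collinear, and \eqref{eq:meanarea} gives the statement on the order.
\end{proof}

In particular $\Min$ has at least three elements. Let $\zeta_1,\dots,\zeta_k$ be extreme points in counterclockwise order, and let $\Pi(x)$ be the convex polygon with vertices $\nabla\log h_{\zeta_i}(x)$. Cutting it into triangles and taking expectations in \eqref{eq:meanarea}, we get
\begin{equation}\label{eq:polygon}
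 \EE\int_{[0,1]^2}|\Pi(x)|\,\ud x=|\operatorname{conv}(\zeta_1,\dots,\zeta_k)|.
\end{equation}

The stationary functions control all other minimal functions. For distinct extreme points $\zeta,\zeta'$, let
\[
 W_{\zeta,\zeta'}=\{\xi\in W:[\zeta,\xi,\zeta']\geq0\}
\]
be the cap between the chord $[\zeta,\zeta']$ and the counterclockwise arc of $\partial W$ from $\zeta$ to $\zeta'$.

\begin{lem}\label{lem:sandwich}
Almost surely,
\[
 \log g(y)-\log g(x)\leq\max_{\xi\in W_{\zeta,\zeta'}}\xi\cdot(y-x)+o(n),
\]
uniformly in $|x|,|y|\leq n$ and in the functions $g$ on the closed counterclockwise arc of $\Min$ from $h_\zeta$ to $h_{\zeta'}$.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, it suffices to consider a locally uniform limit $U$ of functions $n^{-1}\log g_n(n\,\cdot)$ with $g_n$ on the arc, and to show that $\nabla U\in W_{\zeta,\zeta'}$ almost everywhere. By \eqref{eq:growth}, we have $\nabla U\in W$. Moreover $[h_\zeta,g_n,h_{\zeta'}]\geq0$, so the weak convergence of Jacobians gives $[\zeta,\nabla U,\zeta']\geq0$.
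\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Polygons with vertices in $\ext W$ exhaust $W$, so \eqref{eq:polygon} shows that the mean area of $C(x)$ is at least $|W|$. The opposite inequality is proved in Section~\ref{sec:area}, using only Sections~\ref{sec:prelim} and~\ref{sec:stationary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Fix a countable dense subset $E$ of $\ext W$ that contains the ends of all maximal segments of $\partial W$.

\emph{Step 1: the functions $h_\zeta$, $\zeta\in E$, are dense in $\Min$.} Let $C_0(x)\subset C(x)$ be the closed convex hull of their gradients at $x$. By \eqref{eq:polygon}, its mean area is at least $|W|$. By Theorem~\ref{thm:area}, almost surely $C_0(x)=C(x)$ for almost every $x\in[0,1]^2$. Fix one such $x$. Every extreme point of $C(x)$ is then in the closure of the gradients of the $h_\zeta$, and Proposition~\ref{prop:convex} gives the claim.

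\emph{Step 2: a list of the minimal functions.} Suppose that points of $E$ increase strictly to $\zeta$, in the counterclockwise sense. The gradients of the corresponding functions move monotonically along $\partial C(x)$. So these functions have a limit $h_{\zeta-}\in\Min$, which does not depend on the sequence. Define $h_{\zeta+}$ in the same way from the other side.

For a fixed $\zeta$, continuity in probability shows that these limits, when defined, almost surely equal $h_\zeta$. We may assume that this holds for all $\zeta\in E$. Every point of $\ext W\setminus E$ is approached by $E$ from both sides, since it is not an end of a segment. A convergent sequence in $E$ has a constant or strictly monotone subsequence. Hence Step 1 gives
\begin{equation}\label{eq:list}
 \Min=\{h_\zeta:\zeta\in E\}\cup\{h_{\zeta-},h_{\zeta+}:\zeta\in\ext W\setminus E\}.
\end{equation}

\emph{Step 3: tilts.} Given $\eps>0$, cut $\partial W$ at finitely many points of $E$, so that each resulting arc is a segment or has length at most $\eps$. Consider a function $g$ in \eqref{eq:list}, with index $\zeta$. Either $\zeta$ is a cutting point, and then $g=h_\zeta$ has tilt $\zeta$. Or $\zeta$ is interior to an arc $(\zeta',\zeta'')$ of length at most $\eps$. In the second case $g$ lies between $h_{\zeta'}$ and $h_{\zeta''}$, and $W_{\zeta',\zeta''}$ has diameter at most $\eps$. Lemma~\ref{lem:sandwich} then gives
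\[
 \sup_{|x|\leq n}|\log g(x)-\zeta\cdot x|\leq\eps n+o(n),
\]
uniformly in $g$. This proves (i), and shows that the tilt of a function in \eqref{eq:list} is its index.

Continuity of the tilt follows from the uniformity in (i). Surjectivity, monotonicity and the bound on the fibres can be read on \eqref{eq:list}. Fibres with two elements correspond to arcs of $\partial C(x)$ with disjoint non-empty interiors, so there are countably many. This proves (ii).

\emph{Step 4: other harmonic functions.} Let $h=\int_\Min g\,\mu(\ud g)$ have tilt $\zeta$. For a vertex $x\neq0$, Markov's inequality gives $\mu\{g:g(x)\geq|x|^3h(x)\}\leq|x|^{-3}$, which is summable. So for $\mu$-almost every $g$ we have $\zeta(g)\cdot x\leq\zeta\cdot x+o(|x|)$, that is, $\zeta(g)=\zeta$. This proves (iii). The last assertion follows from (iii) and \eqref{eq:list}, since any fixed extreme point may be included in $E$.
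\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Write $\zeta=\nabla\alpha(v)$. We use the following remark twice. Let $a,g,g'\in\Min$ be distinct and let $k\in\Har$. Then
\begin{equation}\label{eq:twolines}
 [g,a,k]=[g',a,k]=0\quad\Longrightarrow\quad k=a .
\end{equation}
Indeed, at a generic point the gradient of $\log k$ lies on two distinct lines through that of $\log a$. So the two gradients coincide, and Proposition~\ref{prop:convex} applies.

We begin with (iii). Let $v$ be regular, and let $k\in\Har$ be the limit of $M(\cdot,y_n)$ along a sequence with direction $v$. Take $\zeta_3\in E\setminus\{\zeta\}$, and $\zeta_1,\zeta_2\in E$ close to $\zeta$ with $\zeta_1,\zeta,\zeta_2,\zeta_3$ in counterclockwise order. As $\zeta$ is approached by $E$ from both sides, we can arrange that $N(\zeta_1)$, $\{v\}$, $N(\zeta_2)$ and $N(\zeta_3)$ are disjoint. Lemma~\ref{lem:carried}, with $\eps$ small, gives
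\begin{equation}\label{eq:three}
 [h_{\zeta_1},k,h_{\zeta_2}]\geq0,\qquad[h_{\zeta_3},h_{\zeta_1},k]\geq0,\qquad[k,h_{\zeta_2},h_{\zeta_3}]\geq0 .
\end{equation}
Let $\zeta_1$ and $\zeta_2$ tend to $\zeta$, so that $h_{\zeta_1}\to h_{\zeta-}$ and $h_{\zeta_2}\to h_{\zeta+}$.

If these two limits differ, they are consecutive in $\Min$, and their gradients bound a segment of $\partial C(x)$. The first inequality puts the gradient of $\log k$ on this segment. So $k$ is a convex combination of $h_{\zeta-}$ and $h_{\zeta+}$. If the two limits are equal to $a$, the last two inequalities give $[h_{\zeta_3},a,k]=0$. Using two different points $\zeta_3$ and \eqref{eq:twolines}, we get $k=a$. This proves (iii). Statement (ii) follows, since for a fixed $\zeta$ the fibre is almost surely a single point.

We turn to (i). Let $y_m\to\infty$ be deterministic with direction $v$, and let $v'$ be any direction of differentiability. Apply \eqref{eq:greenlinear} to $Y_m=\alpha_0(y_m)v'/\alpha_0(v')$. Every limit point in Lemma~\ref{lem:average} has tilt $\nabla\alpha(v')$, so it equals $h_{\nabla\alpha(v')}$ by Theorem~\ref{thm:structure}. By stationarity, the pair in that lemma has the law of $(\omega,M(\cdot,Y_m-z_m))$. Hence $M(\cdot,Y_m-z_m)\to h_{\nabla\alpha(v')}$ in probability. Choosing the best value of $z_m$, we obtain \emph{deterministic} points $y_m'$ such that
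\[
 y'_m/|y'_m|\to v',\qquad\alpha_0(y'_m)\sim\alpha_0(y_m),\qquad M(\cdot,y'_m)\to h_{\nabla\alpha(v')}\ \text{in probability.}
\]
Do this for all $v'$ in a countable dense set $\mathcal V$ of directions of differentiability. From any subsequence, extract a further one along which all these convergences are almost sure. Let $k$ be a limit point of $M(\cdot,y_m)$ along it.

By parts (a) and (c) of Lemma~\ref{lem:carried}, the inequalities \eqref{eq:three} hold with $\zeta_i=\nabla\alpha(v_i)$ whenever $v_i\in\mathcal V$ and $v_1,v,v_2,v_3$ are distinct and in counterclockwise order. Let $v_1,v_2\to v$. Then $\zeta_1,\zeta_2\to\zeta$, and by Proposition~\ref{prop:stationary} we may choose the two sequences so that $h_{\zeta_1},h_{\zeta_2}\to h_\zeta$ almost surely. We get $[h_{\zeta_3},h_\zeta,k]=0$. Since $W$ has non-empty interior, $\zeta_3$ can take two distinct values other than $\zeta$, and \eqref{eq:twolines} gives $k=h_\zeta$. Thus every subsequence has a further subsequence along which $M(\cdot,y_m)\to h_\zeta$ almost surely. This proves (i).
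\end{proof}

\subsection{An example: random layers}\label{sec:layers}
In Theorem~\ref{thm:structure} one cannot replace $\ext W$ by $\partial W$. On $\ZZ^2$, let $p(x,y)=1/(4+V(x_2))$ for $x\sim y$, where the $V(j)$ are independent and uniform in $\{1,2\}$. Define $s>0$ by $\cosh s=3/2$. The function $e^{sx_1}\psi(x_2)$ is harmonic if the ratios $r_j=\psi(j+1)/\psi(j)$ satisfy
\[
 r_j=1+V(j)-1/r_{j-1}.
\]
The associated continued fraction is a stationary solution with $r_j\geq1$, and $r_j\geq2$ when $V(j)=2$. So $\gamma=\EE\log r_0$ is positive. By reflection, both $(s,\gamma)$ and $(s,-\gamma)$ are tilts of positive harmonic functions.

On the other hand, $s$ is the horizontal rate of decay in the homogeneous medium $V\equiv1$. Confining the walk to a wide band of rows where $V=1$ shows that $\alpha(1,0)\leq s$. Hence $\partial W$ contains the segment $\{s\}\times[-\gamma,\gamma]$. By Theorem~\ref{thm:structure}, no positive harmonic function has its tilt in the interior of this segment.

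\section{The case of isoradial graphs}\label{sec:iso}

An isoradial graph whose rhombus angles are bounded away from $0$ and $\pi$ satisfies our geometric assumptions. Our theorems therefore apply to every ergodic family of such graphs, for instance to those whose diamond graph is a Penrose tiling. The weights may be any uniformly elliptic function of the local pattern, with killing bounded below, and they may be perturbed by independent noise. Simple random walk with constant killing on a Penrose tiling is one such case, and it is not covered by the elliptic weights.

For the elliptic weights of \cite{BdTR} we recover the picture of \cite{BR} on ergodic graphs, without a saddle-point analysis. In the notation of \cite{BR}, let $f_t\in\Har$ be the normalized exponential function with parameter $2iK'+t$, where $t\in\RR/4K\ZZ$. It is a product of local factors, so it is stationary and has a deterministic tilt $\zeta(t)$. This tilt is continuous in $t$ and satisfies $\zeta(t+2K)=-\zeta(t)$.

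By Theorem~\ref{thm:structure}, $\zeta(t)$ is an extreme point and $f_t=h_{\zeta(t)}$. The origin is interior to $W$, so the odd closed curve $t\mapsto\zeta(t)$ covers $\partial W$. Hence $W$ is strictly convex and all directions are regular. By density and continuity in $t$, almost surely $\Min$ is the family $(f_t)$, and two members with the same tilt coincide. So $\Min$ is a circle, and by Theorem~\ref{thm:kernel}(iii) the Martin kernel converges in all directions at once.

\section{Minimal positive harmonic functions and area}\label{sec:area}

It remains to prove that the mean area of $C(x)$ is at most $|W|$. By \eqref{eq:polygon}, the polygon spanned by finitely many stationary functions has mean area at most $|W|$. We show that the rest of $C(x)$ has small mean area. The point is to bound it independently of the number of minimal functions involved.

Let $\zeta\neq\zeta'$ be extreme points. Let $e$ be the unit normal to $\zeta'-\zeta$ that points towards the counterclockwise arc from $\zeta$ to $\zeta'$. The \emph{height} of the cap $W_{\zeta,\zeta'}$ is $t=\alpha(e)-\zeta\cdot e$, and
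\begin{equation}\label{eq:height}
 0\leq(\xi-\zeta)\cdot e\leq t\qquad\text{for }\xi\in W_{\z'eta,\zeta'} .
\end{equation}
Let $C_{\zeta,\zeta'}(x)$ be the convex hull of the vectors $\nabla\log g(x)$, where $g$ runs over the closed counterclockwise arc of $\Min$ from $h_\zeta$ to $h_{\zeta'}$. Put $\Lambda=2\pi L$. By \eqref{eq:harnack}, this bounds the perimeter of every convex subset of $C(x)$.

\begin{lem}\label{lem:cap}
We have $\displaystyle\EE\int_{[0,1]^2}|C_{\zeta,\zeta'}(x)|\,\ud x\leq4\Lambda t$.
\end{lem}

\begin{proof}
Let $e'$ be a unit vector orthogonal to $e$, and set $Q_n=\{se+re':0\leq s,r\leq n\}$. Take any finite family $(g_j)_{j\in\ZZ/k\ZZ}$ of functions on the arc, in counterclockwise order. Define
\[
 f_j(x)=\log g_j(x)-\zeta\cdot x,\qquad\bar f_j(se+re')=f_j(re').
\]
By Lemma~\ref{lem:sandwich} and \eqref{eq:height},
\begin{equation}\label{eq:thin}
 \sup_{Q_n}|f_j-\bar f_j|\leq tn+o(n),
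\end{equation}
where the error does not depend on $j$ or on the family.

By Proposition~\ref{prop:convex}, the vectors $\nabla\log g_j(x)$ are the vertices of a convex polygon in counterclockwise order. Its area is
\[
 J(f)=\frac12\sum_j\nabla f_j\wedge\nabla f_{j+1}.
\]
The gradients of the $\bar f_j$ are all parallel, so $J(\bar f)=0$. With $\sigma_j=f_j+\bar f_j$, polarization gives
\[
 J(f)=J(f)-J(\bar f)=\frac14\sum_j\nabla(f_j-\bar f_j)\wedge\nabla(\sigma_{j+1}-\sigma_{j-1}).
\]
By \eqref{eq:stokes},
\begin{equation}\label{eq:boundary}
 \int_{Q_n}J(f)=\frac14\oint_{\partial Q_n}\sum_j(f_j-\bar f_j)\,\ud(\sigma_{j+1}-\sigma_{j-1}).
\end{equation}

At each generic point, $\sum_j|\nabla f_{j+1}-\nabla f_{j-1}|$ is at most twice the perimeter of the polygon, hence at most $2\Lambda$. The same bound holds for the derivatives along any line, at almost every point of that line, because these are limits of derivatives taken in an adjacent triangle. It therefore also holds for the $\bar f_j$. Along $\partial Q_n$, the absolute values of the tangential derivatives of the functions $\sigma_{j+1}-\sigma_{j-1}$ thus have sum at most $4\Lambda$, \emph{whatever the value of $k$}. As $\partial Q_n$ has length $4n$, \eqref{eq:thin} and \eqref{eq:boundary} yield
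\[
 \int_{Q_n}J(f)\leq4\Lambda\,(t+o(1))\,n^2,
\]
uniformly in the family.

Let the family increase to a countable dense subset of the arc. By monotone convergence, the same bound holds for $\int_{Q_n}|C_{\zeta,\zeta'}(x)|\,\ud x$. This integrand is bounded and stationary. Dividing by $n^2$, taking expectations and letting $n\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:area}]
Let $\delta>0$ be small. Choose directions of differentiability $v_i$, $i\in\ZZ/k\ZZ$, in counterclockwise order and with consecutive angles at most $\delta$. Put $\zeta_i=\nabla\alpha(v_i)$.

Suppose that $\zeta_i\neq\zeta_{i+1}$. The normal $e$ to this chord lies between $v_i$ and $v_{i+1}$, so $e=av_i+bv_{i+1}$ with $a,b\in[0,1]$. By convexity of $\alpha$, the height $t_i$ of the cap satisfies
\[
 t_i\leq b\,(\zeta_{i+1}-\zeta_i)\cdot v_{i+1}
 =b\,(\zeta_{i+1}-\zeta_i)\cdot(v_{i+1}-e)\leq\delta\,|\zeta_{i+1}-\zeta_i| .
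\]
By Proposition~\ref{prop:convex}, $C(x)$ is the union of the polygon $\Pi(x)$ spanned by the gradients of the $\log h_{\zeta_i}$ and of the sets $C_{\zeta_i,\zeta_{i+1}}(x)$ with $\zeta_i\neq\zeta_{i+1}$. Formula \eqref{eq:polygon} and Lemma~\ref{lem:cap} give
\[
 \EE\int_{[0,1]^2}|C(x)|\,\ud x\leq|W|+4\Lambda\,\delta\,\operatorname{length}(\partial W).
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
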